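# Bertrand's theorem without spherical symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** A particle moves on a smooth Riemannian manifold of dimension $n\ge2$ near an attracting power-law centre. The metric, the lower-order terms of the potential and a possible magnetic field are arbitrary. We prove that if the bound orbits are closed, then the exponent is $-1$ or $2$. In the first case the metric has constant curvature, the potential is Kepler's and the magnetic field vanishes, throughout the potential well. In the second case, a system that is smooth and even about the centre is one of Perlick's oscillators. In both classifications, spherical symmetry is a conclusion.

## 1. Results

### What was known

Bertrand [1] proved that the Kepler and harmonic potentials are the only central potentials in Euclidean space whose bound orbits are closed. Darboux [2], Perlick [3], and Zagryadskii, Kudryavtseva and Fedoseev [4] extended the classification to rotationally symmetric metrics. Ballesteros, Enciso, Herranz and Ragnisco [5] identified Perlick's systems as intrinsic Kepler systems and oscillators, and proved them superintegrable.

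Later work treats rotationally symmetric magnetic flows [6] and rotationally symmetric systems with closed orbits at prescribed energies [7]. Other versions assume separation of variables on a space form [8], or quadratic integrals within a family of conformally flat systems [9]. Without such structure, Benedetti, Bimmermann and Sanjay [10] constrain the Hessian of a Hamiltonian that is Zoll near a minimum, and obtain curvature rigidity for symplectic magnetic systems.

To my knowledge, it was not known whether closed orbits force spherical symmetry, even for $-1/|x|+W(x)$ in the Euclidean plane with $W$ smooth.

### Setting

Let $(M,g)$ be a connected smooth Riemannian manifold of dimension $n\ge2$. Let $o\in M$, let $V\in C^\infty(M\setminus\{o\})$, and let $\beta$ be a smooth closed 2-form, the magnetic field. Locally the Hamiltonian is $H=\frac12|p-A|_g^2+V$ with $dA=\beta$. Write $(r,\theta)$ for geodesic polar coordinates at $o$.

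Call $o$ a **centre of exponent $\sigma$**, where $\sigma>-2$ and $\sigma\neq0$, if near $o$
$$V=r^\sigma a(r,\theta)+b(x),\qquad a(0,\theta)\equiv a_0,\qquad \sigma a_0>0 .$$
Here $a$ is smooth up to $r=0$, and $b$ is smooth and normalized by $b(o)=0$. We require $b=o(r^\sigma)$ and $|\beta|=o(r^{\sigma/2-1})$. Both requirements are automatic for $\sigma<1$. Put $V(o)=-\infty$ if $\sigma<0$, and $V(o)=0$ otherwise.

Call $M$ a **well** if, for some $E_*\le\infty$, we have $V<E_*$ on $M$ and $\{V\le E\}$ is compact for every $E<E_*$. Every centre has arbitrarily small neighbourhoods that are wells.

The well **has closed orbits** if, for almost every $E\in(V(o),E_*)$, each orbit of energy $E$ that never reaches $o$ is periodic. No bound on the periods is assumed.

**Theorem.** *Let $M$ be a well with closed orbits around a centre of exponent $\sigma$.*

**(a)** *$\sigma=-1$ or $\sigma=2$.*

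**(b)** *If $\sigma=-1$, then $\beta=0$, and $(M,g)$ is a geodesic ball about $o$, possibly of infinite radius, in the simply connected space of constant curvature $\kappa$. For some $k>0$,*
$$V=-k\sqrt\kappa\,\cot(\sqrt\kappa\,r)+\mathrm{const},$$
*read as $-k/r+\mathrm{const}$ when $\kappa=0$.*

**(c)** *Let $\sigma=2$. Suppose that $V$ is smooth at $o$ and that the system is even: some isometry fixing $o$, with differential $-I$ there, preserves $V$ and $\beta$. Then $\beta=0$, $M$ is a geodesic ball about $o$, and in a radial coordinate $\rho$*
$$g=\frac{d\rho^2}{\chi^2}+\frac{\rho^2}{\chi}\,d\theta^2,\qquad V=\tfrac12\omega^2\rho^2,\qquad \chi=1+\kappa\rho^2+\kappa'\rho^4,$$
*for constants $\omega,\kappa,\kappa'$.*

*Conversely, the systems in (b) and (c) have closed orbits.*

We call these systems the *models*. Those in (c) are Perlick's type II systems with a smooth centre.

**Corollary 1.** *If $W$ is smooth near $0\in\mathbb R^n$ and all collision-free orbits of $-k/|x|+W$ near $0$ with sufficiently negative energy are periodic, then $W$ is constant near $0$.*

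**Corollary 2.** *Let $n=3$ and $\Delta_gV=4\pi k\delta_o+f$, with $k>0$ and $f$ smooth. If $M$ is a well with closed orbits, then $g$ has constant curvature and $f=0$.*

**Corollary 3.** *Let $V=a(x)/r+b(x)$ with $a(o)<0$ and with $g,\beta,a,b$ real-analytic. Suppose that near $o$ the system has $2n-1$ first integrals of class $C^1$, including $H$, that are independent almost everywhere. Then near $o$ it is the Kepler problem on a space of constant curvature.*

Corollary 3 places no restriction on how the integrals depend on the momenta.

### Scope

- Evenness is needed in (c). Let $x_1=X+\frac12(1-\cos X)$. All orbits of the Euclidean potential $\frac12(X^2+x_2^2+\dots+x_n^2)$ have period $2\pi$.
- Smoothness of $g$ at $o$ is needed. The potential $-1/r$ has closed orbits on the cone over any Zoll surface whose geodesics have length $2\pi$.
- Closed orbits at a single energy do not suffice [7].
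- We assume that the leading coefficient $a_0$ is independent of direction. Resonant anisotropic oscillators show that this is needed for $\sigma=2$. I do not know whether it is needed for $\sigma<0$.

The main idea is to compare the system with its rotated copies, whose closed orbits all have the same action. This shows that the non-symmetric part of $H$ has quadratically small integrals along orbits. Abel inversion along nearly radial orbits then bounds its size $m$ by $Cm^{3/2}$, which forces $m=0$.

## 2. Normal form and scaling

Use normal coordinates on a ball $B_R\subset T_oM=\mathbb R^n$ on which $\exp_o$ is an embedding. Choose the radial gauge $A_ix^i=0$. By Gauss's lemma,
$$H=\tfrac12|p|^2+U(x)+\ell(x)\cdot p+q_x(p,p),\qquad \ell\cdot x=0,\quad q_x(x,\cdot)=0, \tag{1}$$
where $U=V+\frac12|A|_g^2$, $\ell=-A^\sharp$ and $q=\frac12(g^{-1}-I)$.

The last two terms of (1) are a linear and a quadratic form in $\Lambda=x\wedge p$, with coefficients smooth in $x$. To see this, put
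$$R_{iajb}=\partial_a\partial_bq_{ij}+\partial_i\partial_jq_{ab}-\partial_i\partial_bq_{aj}-\partial_a\partial_jq_{ib},$$
which is antisymmetric in $(i,a)$ and in $(j,b)$. With $\mathcal D=x\cdot\partial_x$, the constraints in (1) give $x^a(\partial_a\ell_i-\partial_i\ell_a)=(\mathcal D+1)\ell_i$ and $x^ax^bR_{iajb}=\mathcal D(\mathcal D+1)q_{ij}$. Hence
$$\ell_i=x^a\!\int_0^1t\,(\partial_a\ell_i-\partial_i\ell_a)(tx)\,dt,\qquad q_{ij}=x^ax^b\!\int_0^1t(1-t)R_{iajb}(tx)\,dt. \tag{2}$$

Define
$$H^\varepsilon(x,p)=\varepsilon^{-\sigma}H(\varepsilon x,\varepsilon^{\sigma/2}p),\qquad H^0=\tfrac12|p|^2+a_0r^\sigma .$$
The orbits of $H^\varepsilon$ are rescaled orbits of $H$. As $\varepsilon\to0$, we have $H^\varepsilon\to H^0$ in $C^\infty$ on compact subsets of $\{x\ne0\}$.

For a constant $\delta\in(0,1)$ we use the primitive $\lambda=p\cdot dx-\delta\,d(x\cdot p)$ of the symplectic form. It satisfies
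$$\lambda(X_H)=(1-\delta)\,p\cdot\partial_pH+\delta\,x\cdot\partial_xH. \tag{3}$$

## 3. Two lemmas on Reeb flows

A *Reeb level* is a regular level $\Sigma$ of a Hamiltonian $K$ on an exact symplectic manifold, with $\lambda(X_K)>0$ on $\Sigma$. Its *Reeb flow* $\phi$ is the possibly incomplete flow of $X_K/\lambda(X_K)$. All our flows will be at least $C^1$. The period of a closed Reeb orbit is its action $\oint\lambda$. By Stokes' theorem, the period is constant in a $C^1$ family of closed orbits.

The first lemma extends Wadsley's theorem to allow collision orbits. Its proof adapts Epstein's [11]. We use Newman's theorem [12]: a finite-order homeomorphism of a connected manifold that fixes a nonempty open set pointwise is the identity.

**Lemma 1.** *Let $\Sigma$ be a connected Reeb level. Suppose its non-periodic points lie in a countable union of $C^1$ submanifolds of codimension at least $2$. If $\phi$ is complete, codimension at least $1$ suffices. Then some $\phi_T$, $T>0$, is the identity wherever it is defined.*

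*Proof.* Let $\mathcal G$ be the set of points having a connected neighbourhood $O$ on a dense subset of which some $\phi_T$, $T>0$, is defined and equals the identity. This set is open and invariant.

For such $O$, the set $O'=O\cap\operatorname{dom}\phi_T$ is connected and dense. Indeed, $O\setminus O'$ is empty in the complete case, and otherwise is a relatively closed set of non-periodic points. The flow gives a circle action on the saturation of $O'$. By Newman's theorem, a residual set of points there has one and the same minimal period. So each component $\mathcal U$ of $\mathcal G$ has a generic minimal period $T_{\mathcal U}$, and $\phi_{T_{\mathcal U}}$ fixes every point of $\overline{\mathcal U}$ at which it is defined. It remains to show that $\mathcal B=\Sigma\setminus\mathcal G$ is empty.

Suppose it is not. The periodic points form a countable union of compact sets. By Baire's theorem there is an open set $O$ such that $O\cap\mathcal B$ is nonempty and either consists of periodic points or lies in one of the given submanifolds $Z$. In the second case, shrink $O$ to a chart in which $Z$ is flat.

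- If $\operatorname{codim}Z\ge2$, then $O\setminus Z$ lies in one component of $\mathcal G$. This gives $O\subset\mathcal G$, a contradiction.
- If $\operatorname{codim}Z=1$, then $O$ is covered by the closures of at most two components. By completeness, all its points are periodic.

So we may assume that $O\cap\mathcal B$ consists of periodic points. The minimal period $\operatorname{per}$ is lower semicontinuous on this Baire space, so it has a continuity point $z$. Let $D$ be a small transversal disc at $z$, and let $f$ be the Poincaré map with return time near $\operatorname{per}(z)$. For $D$ small, $f$ fixes $D\cap\mathcal B$ pointwise.

Let $\mathcal U$ be a component of $\mathcal G$ meeting $D$, and let $y\in D$ be a boundary point of $\mathcal U\cap D$. Then $y\in\mathcal B$, and $T_{\mathcal U}=j\operatorname{per}(y)$ for an integer $j$. Define $h=f$ on $\mathcal U\cap D$ and $h=\mathrm{id}$ elsewhere. This map is continuous and $h^j=\mathrm{id}$ near $y$. It is therefore a finite-order homeomorphism of a small connected neighbourhood of $y$ in $D$.

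The set $\mathcal U\cap D$ is not dense in that neighbourhood, since $y\notin\mathcal G$. Newman's theorem gives $h=\mathrm{id}$ there, and so $j=1$. Thus $T_{\mathcal U}$ is close to $\operatorname{per}(z)$, and $f=\mathrm{id}$ on all of $\mathcal U\cap D$.

Hence $f=\mathrm{id}$ on $D$. The return time is then constant, so $z\in\mathcal G$, a contradiction. ∎

The second lemma is a version of the variational reduction of Weinstein and Ginzburg [13].

**Lemma 2.** *Let Reeb levels $\Sigma_\varepsilon$ and their flows converge in $C^1$, locally, to a smooth Reeb level $\Sigma_*$ and its flow. Let $N\subset\Sigma_*$ be a compact set on which $\phi_T=\mathrm{id}$ and $D\phi_T$ is unipotent. For $\Sigma_\varepsilon$ close to $\Sigma_*$, there is a $C^1$ function $S_\varepsilon$ on the part of $\Sigma_\varepsilon$ in a fixed neighbourhood of $N$ with these properties.*

1. *A point $z$ is critical exactly when its orbit has a period close to $T$. That period is $S_\varepsilon(z)$.*
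2. *If the flow is smooth, then at a critical point $\operatorname{Hess}S_\varepsilon(v,v)=d\lambda(\mathcal Mv,v)$, where $\mathcal M=D\phi_{S_\varepsilon(z)}(z)$.*

*The function inherits the continuous, Lipschitz or smooth dependence of the flow on $z$ and $\varepsilon$.*

*Proof.* Fix a Riemannian metric on phase space, and let $X_*$ be the limiting vector field. By the implicit function theorem, at a unique time close to $T$ the orbit of $z$ reaches a point $P(z)=\exp_zw$ with $w$ small and orthogonal to $X_*(z)$. Let $S_\varepsilon(z)$ be the integral of $\lambda$ over this orbit segment followed by the short geodesic back to $z$.

In Stokes' formula only the geodesic contributes. So, in local coordinates and for $v\in T_z\Sigma_\varepsilon$,
$$dS_\varepsilon(v)=-\tfrac12\,d\lambda(v+DP\,v,\;w)+O(|w|^2|v|).$$
The vector $w$ is nearly tangent to $\Sigma_*$. On $T\Sigma_*/\mathbb RX_*$ the form $d\lambda$ is nondegenerate and $I+D\phi_T$ is invertible. Hence $|dS_\varepsilon|$ is comparable to $|w|$, which proves the first property.

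At a critical point, $Dw=DP-I$, and $DP=\mathcal M$ modulo the flow direction. Differentiating the formula gives the second property. ∎

## 4. The exponent: proof of (a)

**Lemma 3.** *At an energy $E>V(o)$, the orbits that reach $o$ lie in a countable union of $n$-dimensional $C^1$ submanifolds.*

*Proof.* We use a blow-up of McGehee type [14]. Take the variables $r$, $\rho=r^{|\sigma|/2}$, $\theta$ and $\nu=\dot x/|\dot x|$, and the time $ds=|\dot x|\,dt/r$. Eliminate $|\dot x|$ by the energy relation and treat $\rho$ as an independent variable. The equations then extend smoothly to $r=\rho=0$. With $c=\theta\cdot\nu$ and $\mu=\frac12\min(\sigma,0)>-1$, they read
$$r'=cr,\qquad \rho'=\tfrac12|\sigma|c\rho,\qquad \theta'=\nu-c\theta,\qquad \nu'=\mu(\theta-c\nu)+O(r+\rho).$$
Thus $c'=(1+\mu)(1-c^2)+O(r+\rho)$.

On an orbit falling into $o$ we have $s\to\infty$. Also $c\to-1$, because otherwise $c$ would become and remain positive. So the orbit approaches the sphere of equilibria $Z=\{r=\rho=0,\ \nu=-\theta\}$.

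The eigenvalues normal to $Z$ are $-1$, $-|\sigma|/2$, and $1+\mu$ with multiplicity $n-1$. The unstable directions lie in $\{r=\rho=0\}$. By the stable manifold theorem for normally hyperbolic manifolds [15], the orbit eventually lies in a fixed $C^1$ graph $\nu=\nu(r,\rho,\theta)$. Setting $\rho=r^{|\sigma|/2}$ gives an $n$-dimensional submanifold. Its images under the flow at rational times contain all orbits falling into $o$. Orbits leaving $o$ are treated by reversing time and $\beta$. ∎

Suppose $\sigma\notin\{-1,2\}$. On the level $H^0=a_0$, let $\Theta(L)$ be the angle between successive apocentres of an orbit with $|\Lambda|=L$. Its limits are classical [16, §8]:

- At the circular orbit, $\Theta\to2\pi/\sqrt{2+\sigma}$.
- As $L\to0$, $\Theta\to2\pi/(2+\sigma)$ if $\sigma<0$, and $\Theta\to\pi$ if $\sigma>0$.

These limits differ. So there are $L_0$ and an integer $j>0$ with $\Theta'(L_0)\ne0$ and $j\Theta(L_0)\in2\pi\mathbb Z$.

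Let $\Sigma_\varepsilon=\{H^\varepsilon=a_0,\ 0<r<2\}$. Choose a small $\varepsilon$ for which the closed-orbit hypothesis holds at energy $a_0\varepsilon^\sigma$.

If $n=2$, Moser's twist theorem [17] gives quasi-periodic, non-periodic orbits near $L=L_0$. This is a contradiction.

Let $n\ge3$. By (3) with $\delta=\frac12$, we have $\lambda(X_{H^\varepsilon})\ge c(|p|^2+r^\sigma)$ for some $c>0$, so $\Sigma_\varepsilon$ is a Reeb level. By Lemma 3, its collision orbits have codimension $n-1\ge2$. By Lemma 1, the linearized return map of every closed orbit has finite order.

The compact hypersurface $N=\{L=L_0\}\subset\Sigma_0$ consists of orbits that close after $j$ radial periods, with a common action $T$. After $j$ radial periods a nearby state is rotated in its own plane through $j\Theta(L)$. So along $N$, modulo the flow direction,
$$D\phi_T\,v=v+j\Theta'(L_0)\,dL(v)\,X_L .$$
This is unipotent, and Lemma 2 applies. Moreover $N$ is critical for $S_0$, with Hessian a nonzero multiple of $dL^2$.

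Choose the sign for which $\pm S_\varepsilon$ is strictly convex in the normal variable of a tubular neighbourhood of $N$. Minimize it in that variable, and then maximize over $N$. This gives a critical point at which the Hessian of $\pm S_\varepsilon$ has exactly one positive eigenvalue.

The return map $\mathcal M$ at this point has finite order. So on the symplectic quotient of the tangent space by the flow direction, it commutes with a complex structure $J$ compatible with $d\lambda$. The form $d\lambda(\mathcal Mv,v)$ is then $J$-invariant, and both its positive and negative indices are even. This contradiction proves (a). ∎

From now on we are in case (b) or (c).

## 5. The symmetric case

Call $R>0$ **good** if $\exp_o$ embeds $B_R$, the Hamiltonian (1) is $O(n)$-invariant over $B_R$, and $\partial_rV>0$ for $0<r<R$.

The next lemma is essentially the known classification [2–4]. We give a short proof that also covers radii at which there are no circular orbits.

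**Lemma 4.** *If $R$ is good, the system on $B_R$ is a model. The models have closed orbits.*

*Proof.* An $O(n)$-invariant vector field tangent to the spheres vanishes. So $A=0$, $V=V(r)$ and $g=dr^2+s(r)^2d\theta^2$, with $s$ smooth and odd.

Define $y$ by $dy/dr=-s^{-2}$ and $y=1/r+O(r)$, and put $G=s^{-2}$. Near $o$, the difference $G-y^2$ is a smooth function of $y^{-2}$. Let $\kappa$ be its value at $o$. With the polar angle $\varphi$ as time, the orbit equation is
$$(dy/d\varphi)^2+G+2V/L^2=2E/L^2. \tag{4}$$

Fix $R'<R$. For small $L$, the function $L^2G/2+V$ has a single critical point on $(0,R']$, a nondegenerate minimum. This holds because $s^3V'/s'$ has positive derivative for small $r>0$, while $V'>0$ elsewhere.

For these $L$ and for energies below $V(R')$, the period of (4) is a smooth function of $(E,L)$. It lies in $2\pi\mathbb Q$ almost everywhere, so it is constant. Small nearly circular orbits show that it equals $2\pi/\sqrt{2+\sigma}$.

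The period function of a one-dimensional well determines its width [18, §12]. So the turning points $y_1>y_2$ satisfy
$$(y_1-y_2)^2-\frac{8E}{(2+\sigma)L^2}\quad\text{is independent of }E. \tag{5}$$
We expand (5) as $L\to0$. Let $Y$ be the value of $y$ at which $V=E$, so that $y_2=Y+O(L^2)$.

*Case $\sigma=-1$.* After subtracting a constant, $V=-ky+O(1/y)$. Then $y_1=2k/L^2+E/k+O(L^2)$. The coefficient of $L^{-2}$ in (5) is $-4(E+kY)$, so $V=-ky$ exactly. It follows that
$$y_1=\frac{2k}{L^2}-Y-\frac{L^2(Y^2+\kappa)}{2k}+O(L^4),\qquad y_2=Y+\frac{L^2G(Y)}{2k}+O(L^4).$$
The constant term in (5) is $2(Y^2-\kappa-G(Y))$. Thus $G=y^2+\kappa$. Integrating $dy/dr=-G$ gives the model (b).

*Case $\sigma=2$.* Here $V=\omega^2/(2y^2)+O(y^{-4})$. Both $Ly_1$ and $y_2$ are smooth functions of $(L^2,E)$, and
$$L^2y_1^2=2E-L^2\big(\kappa+\omega^2/(2E)\big)+O(L^4).$$
The odd powers of $L$ in (5) come from $-2y_1y_2$. So the Taylor coefficients of $Ly_1y_2$ are independent of $E$. The first is $\sqrt{2E}\,Y$, which gives $V=\omega^2/(2y^2)$ exactly. Then
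$$L^2y_1^2y_2^2=\omega^2+L^2Y^2\big(G(Y)-Y^2-\kappa\big)+O(L^4).$$
Thus $G=y^2+\kappa+\kappa'y^{-2}$. This is the model (c), with $\rho=1/y$.

Conversely, (4) makes $y$ a harmonic oscillation in $\varphi$ of frequency $1$ in model (b). It makes $y^2$ a harmonic oscillation of frequency $2$ in model (c). So bound orbits close. ∎

## 6. Closed orbits force symmetry

**Proposition 5.** *Let $R_0\ge0$. If $R_0>0$, assume that $R_0$ is good, and that on a slightly larger ball $\exp_o$ is an embedding and $\partial_rV>0$. Then some $R>R_0$ is good.*

Throughout the proof, $\varepsilon\in[R_0,R_1]$ with $R_1-R_0$ small. The rescaled position ranges over a fixed ball of radius slightly larger than $1$. Constants are independent of $\varepsilon$. A bar denotes the average over $O(n)$, and $e_\varepsilon=\bar U^\varepsilon(1)$.

For $R_1$ close to $R_0$, the function $r^{1-\sigma}\partial_r\bar U^\varepsilon$ is smooth up to $r=0$ and bounded below by a positive constant.

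### Step 1. Regularization

If $\sigma=2$, put $K^\varepsilon=H^\varepsilon-e_\varepsilon$.

If $\sigma=-1$, put $K^\varepsilon=r(H^\varepsilon-e_\varepsilon)$. Following Moser [19], add the collision states $\xi=0$, $\zeta\ne0$, using the chart
$$\xi=p/|p|^2,\qquad \zeta=|p|^2x-2(x\cdot p)p .$$
In this chart
$$x=|\xi|^2\zeta-2(\zeta\cdot\xi)\xi,\qquad r=|\xi|^2|\zeta|,\qquad r|p|^2=|\zeta|,$$
$$\Lambda=\zeta\wedge\xi,\qquad x\cdot p=-\zeta\cdot\xi,\qquad x\cdot dp=\zeta\cdot d\xi .$$
So $\lambda$ and the symplectic form extend smoothly. By (2), so does every term of $K^\varepsilon$ except
$$rU^\varepsilon=a_0+r\,w^\varepsilon(r,\theta).$$
Here $w^\varepsilon$ is smooth in polar coordinates and depends continuously on $\varepsilon$ in $C^\infty$.

The direction $\theta$ is homogeneous of degree $0$ in $\xi$. Therefore, on compact sets,
$$\|r\,w(r,\theta)\|_{C^1}\le C\|w\|_{C^1},\qquad \|r\,w(r,\theta)\|_{C^{1,1}}\le C\|w\|_{C^2}. \tag{6}$$
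Thus $K^\varepsilon$ is uniformly $C^{1,1}$, and smooth off $\{\xi=0\}$. At $\xi=0$ the $\xi$-component of $X_{K^\varepsilon}$ has length $\frac12$, so orbits meet this set at isolated times. Dominated convergence in the variational equation shows that the flow is $C^1$ and depends continuously on $\varepsilon$ in $C^1$. It is also locally Lipschitz in $\varepsilon>0$. The same argument applies to the Reeb flow.

In both cases $\bar K^\varepsilon$ is smooth, with uniform bounds on all derivatives. The levels $\Sigma_\varepsilon=\{K^\varepsilon=0\}$ and $\bar\Sigma_\varepsilon=\{\bar K^\varepsilon=0\}$ are compact.

The level $\Sigma_*=\Sigma_{R_0}$ lies over $r\le1$, where $H^{R_0}$ is a model. For small $\delta$, formula (3) gives $\lambda(X_{H^{R_0}})\ge c(|p|^2+r^\sigma)$ there. So $\Sigma_*$ is a connected Reeb level, collision states included. The same holds for the nearby levels $\Sigma_\varepsilon$.

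### Step 2. All orbits close with the same action

The orbits through $o$ are swept out from an $(n-1)$-sphere nowhere tangent to the flow. So they lie in countably many submanifolds of codimension $n-1\ge1$. Lemma 1 gives a common period $T$ on $\Sigma_*$.

The level $\Sigma_\varepsilon$ corresponds to the energy $\bar U(\varepsilon)$, and $\bar U'>0$. So Lemma 1 also gives a common period on $\Sigma_\varepsilon$ for almost every $\varepsilon$.

Apply Lemma 2 with $N=\Sigma_*$. The numbers $\max S_\varepsilon$ and $\min S_\varepsilon$ are periods of closed orbits, so their ratio is rational for almost every $\varepsilon$. The ratio is continuous, locally Lipschitz for $\varepsilon>0$, and equal to $1$ at $R_0$. Its image is therefore an interval of measure zero, so it is identically $1$.

Hence $S_\varepsilon$ is a constant $T_\varepsilon$ close to $T$. For every $\varepsilon$, each orbit on $\Sigma_\varepsilon$ closes with action $T_\varepsilon$.

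### Step 3. Measuring the asymmetry

For orthonormal vectors $\theta,\vartheta$, formula (1) gives
$$(H^\varepsilon-\bar H^\varepsilon)\big(r\theta,\;p_r\theta+\tfrac Lr\vartheta\big)=\sum_{i=0}^2\psi_i^\varepsilon(r,\theta,\vartheta)\,L^i .$$
The functions $\psi_i^\varepsilon$ are smooth up to $r=0$ and depend continuously on $\varepsilon\in[0,R_1]$ in $C^\infty$. This follows from (2) and, when $\sigma=-1$, from $\psi_0^\varepsilon=w^\varepsilon-\bar w^\varepsilon$. Put
$$m(R)=\max_i\ \sup_{0\le\varepsilon\le R}\ \sup_{r\le1,\ \theta,\vartheta}|\psi_i^\varepsilon| .$$
This function is continuous and nondecreasing, and $m(R_0)=0$. We must show that $m(R)=0$ for some $R>R_0$.

Write $f^\varepsilon=\tilde O(m^s)$ if $\sup|f^\varepsilon|\le C_\eta\,m(\varepsilon)^{s-\eta}$ for every small $\eta>0$. The interpolation inequality $\|f\|_{C^j}\le C\|f\|_{C^0}^{1-j/N}\|f\|_{C^N}^{j/N}$ gives the following rule.

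> **(I)** If a family is $\tilde O(m^s)$ and is bounded in every $C^N$, then all its derivatives are $\tilde O(m^s)$.

Let $u=K^\varepsilon-\bar K^\varepsilon$. We claim that
$$|u|+|du|=\tilde O(m)\quad\text{on }\Sigma_\varepsilon\cup\bar\Sigma_\varepsilon. \tag{7}$$
On compact subsets of $\{r\le1\}$, apply (I) to each of the three terms of $u$. For the term $r\psi_0^\varepsilon$ in the case $\sigma=-1$, apply (I) to $\psi_0^\varepsilon$ and use (6).

This covers $\bar\Sigma_\varepsilon$, which lies over $r\le1$. At $r=1$ the rescaled potential satisfies $V^\varepsilon\ge e_\varepsilon-Cm$, and its radial derivative is bounded below for $r\ge1$. So $\Sigma_\varepsilon$ lies over $r\le1+Cm$. Since $du$ is uniformly Lipschitz, (7) follows.

### Step 4. A quadratic estimate

Let $\tau$ denote time for the Hamiltonian flows of $K^\varepsilon$ and $\bar K^\varepsilon$. Let $\tau_*$ be the time in which a radial orbit of $\Sigma_*$ accumulates action $T$. The hypersurface $\Pi=\{x\cdot p=0\}$ is transverse to the flow near the turning points $(\theta,0)$, because $\partial_rV>0$.

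For $L$ in a small fixed interval about $0$, take
$$z=(r_L\theta,\ L\vartheta/r_L)\in\bar\Sigma_\varepsilon,\qquad r_L\text{ close to }1 .$$
Let $\gamma$ be the orbit of $\bar K^\varepsilon$ from $z$ until its return to $\Pi$ at a time close to $\tau_*$. It depends smoothly on $L$, with uniform bounds, and $\Lambda=L\,\theta\wedge\vartheta$ along it. We claim that
$$\int_\gamma u\,d\tau=\tilde O(m^2). \tag{8}$$

For $Q\in O(n)$, consider the rotated Hamiltonian $K_Q=K^\varepsilon\circ Q=\bar K^\varepsilon+u\circ Q$. Changing $r_L$ by $O(m)$ gives a point of $\{K_Q=0\}\cap\Pi$. By Step 2, its orbit $\Gamma_Q$ closes with action $T_\varepsilon$, at a time $\tau_Q$ close to $\tau_*$.

By (7), Gronwall's inequality and transversality to $\Pi$, the durations of $\Gamma_Q$ and $\gamma$ differ by $\tilde O(m)$. When parametrized over $[0,1]$, the two curves are $\tilde O(m)$-close in $C^1$. These bounds are uniform in $Q$, so the same is true of $\Gamma_Q$ and $\Gamma_I$.

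Consider the functional on loops
$$\mathcal A_Q(\Gamma,\tau)=\oint_\Gamma\lambda-\tau\int_0^1K_Q(\Gamma(s))\,ds .$$
It is stationary at $(\Gamma_Q,\tau_Q)$, with value $T_\varepsilon$. Since $K_Q$ is uniformly $C^{1,1}$, Taylor's formula gives $\mathcal A_Q(\Gamma_I,\tau_I)=T_\varepsilon+\tilde O(m^2)$. But $\oint_{\Gamma_I}\lambda=T_\varepsilon$ as well. Therefore
$$\int_{\Gamma_I}K_Q\,d\tau=\tilde O(m^2).$$
Average over $Q$. Since $\bar K^\varepsilon=-u$ on $\Gamma_I$, we obtain $\int_{\Gamma_I}u\,d\tau=\tilde O(m^2)$. By (7) and the Lipschitz bound on $du$, replacing $\Gamma_I$ by $\gamma$ changes this integral by $\tilde O(m^2)$. This proves (8).

### Step 5. Abel inversion

We prove by induction on $i=0,1,2$ that
$$\psi_i^\varepsilon=\tilde O(m^2)\quad\text{on }r\le1. \tag{9}$$

Split the integral in (8) according to the degree in $\Lambda$:
$$\int_\gamma u\,d\tau=J_0(L)+LJ_1(L)+L^2J_2(L).$$
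We have $|J_i|\le C\sup|\psi_i^\varepsilon|$. By (2), $J_1$ and $J_2$ are smooth in $L$, with uniform bounds.

Assume (9) for all indices below $i$. Then $\sum_{j\ge i}L^jJ_j=\tilde O(m^2)$. If $i=0$, set $L=0$. If $i>0$, differentiate $i$ times at $L=0$ using (I). In either case $J_i(0)=\tilde O(m^2)$.

For $L=0$ the orbit $\gamma$ is radial. If $\sigma=-1$, it stays on the ray through $\theta$, and $r\,d\tau$ is the element of physical time. If $\sigma=2$, it also covers the opposite ray, and evenness gives $\psi_i^\varepsilon(r,-\theta,-\vartheta)=\psi_i^\varepsilon(r,\theta,\vartheta)$. In both cases we conclude that
$$\int_0^1\frac{\psi_i^\varepsilon(r,\theta,\vartheta)\,dr}{\sqrt{\bar U^\varepsilon(1)-\bar U^\varepsilon(r)}}=\tilde O(m^2). \tag{10}$$
For $\varepsilon\le R_0$ this integral vanishes.

Fix $R\in(R_0,R_1]$ and $\theta,\vartheta$. Put $\psi=\psi_i^R(\cdot,\theta,\vartheta)$ and $h(r)=r^{1-\sigma}\partial_r\bar U^R(r)$. For $t\in[0,1]$ define
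$$D(t,s)=\int_s^1h(tv)\,v^{\sigma-1}dv,\qquad F(t)=\int_0^1\frac{\psi(ts)}{\sqrt{D(t,s)}}\,ds .$$
For $t>0$ we have $D(t,s)=t^{-\sigma}(\bar U^R(t)-\bar U^R(ts))$. The function $D$ is comparable to $\int_s^1v^{\sigma-1}dv$, and $|\partial_t^jD|\le C_jD$. So $F$ is bounded in every $C^N[0,1]$, uniformly in $R,\theta,\vartheta$.

By scaling,
$$\psi_i^{tR}(r)=t^{d_i}\psi_i^R(tr),\qquad d_i=-\sigma+i(1+\sigma/2)\le2 .$$
So the integral (10) at $\varepsilon=tR$ equals $t^{d_i}F(t)$. Since $m$ is nondecreasing, $t^2F=\tilde O(m(R)^2)$. Taylor's formula gives $\sup|F|\le\frac12\sup|(t^2F)''|$, so (I) gives $F=\tilde O(m(R)^2)$.

Abel's inversion formula reads
$$\pi\int_0^t\psi(r)\,dr=t\int_0^1F(ts)\,\frac{s^{\sigma/2}h(ts)}{\sqrt{D(t,s)}}\,ds .$$
It follows from Fubini's theorem and $\int_a^b((b-v)(v-a))^{-1/2}dv=\pi$. For both values of $\sigma$ the kernel is at most $C(1-s)^{-1/2}$. Thus the primitive of $\psi$ is $\tilde O(m(R)^2)$. By (I), so is $\psi$. This proves (9).

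Taking suprema in (9) gives
$$m(R)\le C\,m(R)^{3/2}\qquad(R_0\le R\le R_1).$$
Since $m(R)\to0$ as $R\downarrow R_0$, we have $m(R)=0$ for some $R>R_0$. So $H=\bar H$ over $B_R$, and $R$ is good. ∎

## 7. Conclusion of the proofs

**Proof of (b) and (c).** Proposition 5 with $R_0=0$ shows that good radii exist. Let $R_0\le\infty$ now be their supremum. By Lemma 4 the system on $B_{R_0}$ is a model. Put $E_0=\lim_{r\uparrow R_0}V(r)$.

For $R<R_0$, the set $\exp_o\overline{B_R}$ is the component of $\{V\le V(R)\}$ containing $o$. Any point of $M$ is joined to $o$ by a path on which $\max V<E_*$. So if $E_0=E_*$, then $M=\exp_oB_{R_0}$ and we are done.

Suppose $E_0<E_*$. Then $\exp_oB_{R_0}$ is relatively compact, so it has finite volume, and $V$ is bounded above on it.

At the maximal radius of any model, either $V\to+\infty$ or the volume diverges. This is clear in (b). In (c), either $\rho\to\infty$, or $\rho$ tends to the first zero of $\chi$, where $\int\rho^{n-1}\chi^{-(n+1)/2}d\rho$ diverges. So $R_0$ is smaller than the maximal radius.

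By relative compactness, $\exp_o$ is defined near $\overline{B_{R_0}}$. By continuity it pulls $g$ and $V$ back to the model on this closed ball, so it is an immersion there. It is also injective there, because $V$ determines $r$ and $\operatorname{grad}V=V'(r)\partial_r$ determines the radial geodesic. Hence it embeds a slightly larger ball, on which $\partial_rV>0$. Proposition 5 then gives a good radius larger than $R_0$, a contradiction.

The converse is contained in Lemma 4. ∎

**Proof of Corollaries 1 and 2.** Corollary 1 is (b) with $g$ flat. In dimension three, Hadamard's parametrix and elliptic regularity give $V=a(x)/r+b(x)$, with $a,b$ smooth and $a(o)=-k$. So (b) applies. The potential in (b) is harmonic away from $o$ when $n=3$, so $f=0$. ∎

**Proof of Corollary 3.** For small $\varepsilon$, the regularized level $\Sigma_\varepsilon$ of Step 1 is compact and connected. By (2), its Reeb flow is real-analytic.

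For almost every $\varepsilon$, Poincaré recurrence gives a recurrent, collision-free point of $\Sigma_\varepsilon$ at which the integrals are independent. The $2n-2$ integrals other than $H$ are coordinates on a small transversal disc there. So the point is periodic, and its Poincaré map is the identity.

Thus some $\phi_T$ is the identity on an open set. By analyticity it is the identity on all of $\Sigma_\varepsilon$. A small well therefore has closed orbits, and (b) applies. ∎
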